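\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb R}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\newcommand\vv{\langle v\rangle}
\newcommand\yy{\langle y\rangle}
\newcommand\one{\mathbf 1}
\newcommand\KK{\mathcal K}
\newcommand\CC{\mathcal C}
\newcommand\TT{\mathcal T}
\newcommand\MM{\mathcal M}
\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}

\begin{document}

\title{Singular limits for the Riemann problem.\\ The Boltzmann equation with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the self-similar kinetic approximation of the Riemann problem of gas dynamics, namely the Boltzmann equation for hard spheres $\del_t f+v_1\del_x f=Q(f)/(\eps\,t)$ with two Maxwellians as initial data. The two densities, velocities along the $x$-axis, and temperatures are arbitrary, and the collision kernel is not truncated. For every $\eps>0$ we construct a self-similar solution $f=F^\eps(x/t,v)$ on the whole line, which conserves mass, momentum, and energy locally. All admissible solutions obey bounds that are uniform as $\eps\to0$, and they converge strongly to the Maxwellian of the classical Riemann solution of the Euler equations. This solution may contain shocks of any strength, rarefactions, and a contact discontinuity or a vacuum. The entropy production concentrates on the shocks. A half-space with a reflecting wall is also covered.
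\end{abstract}

\section{Introduction}

This paper is concerned with the Euler equations of a monatomic gas in one space dimension,
\be\label{euler}
\begin{gathered}
\del_t\rho+\del_x(\rho u)=0,\qquad \del_t(\rho u)+\del_x(\rho u^2+p)=0,\\
\del_t(\rho u^2+3p)+\del_x\bigl(u\,(\rho u^2+5p)\bigr)=0,\qquad p=\rho\theta,
\end{gathered}
\ee
for the unknown $U=(\rho,u,\theta)$, with Riemann data
\be\label{data}
U(0,x)=U_l\ \mbox{ for }x<0;\qquad U_r\ \mbox{ for }x>0.
\ee
Here $U_l,U_r$ are arbitrary states with positive density and temperature. This problem has exactly one solution $U=U(x/t)$ made of a $1$-wave and a $3$-wave, each a Lax shock or a centered rarefaction (possibly trivial), separated by a contact discontinuity or by a vacuum \cite{Smoller,Toro}. We call it the {\sl classical Riemann solution}. Our aim is to derive it from kinetic theory.

Dafermos \cite{Dafermos} proposed to multiply the viscosity by $t$, so that the regularized Riemann problem keeps its invariance under dilations. Slemrod and Tzavaras \cite{ST,Tz94} did the same with the mean free path, and justified the fluid limit for the Broadwell model, which has three velocities. We apply their scaling to the Boltzmann equation itself:
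\be\label{boltz}
\del_t f+v_1\,\del_x f=\frac1{\eps\,t}\,Q(f),\qquad t>0,\ x\in\RR,\ v=(v_1,v_\perp)\in\RR^3.
\ee
The collision operator is that of hard spheres,
$$
Q(f)=Q^+(f)-Q^-(f)=\iint |g|\,(f'f'_*-ff_*)\,dv_*\,d\sigma ,
$$
where $g=v-v_*$, $d\sigma$ is the uniform probability on $\mathbb S^2$, and $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at $v',v'_*=(v+v_*\pm|g|\sigma)/2$. The initial data are
\be\label{kdata}
f(0,x,v)=M_0(x,v):=M_l(v)\ \mbox{ for }x<0;\qquad M_r(v)\ \mbox{ for }x>0,
\ee
where $M_l=M_{U_l}$, $M_r=M_{U_r}$, and $M_U(v)=\rho\,(2\pi\theta)^{-3/2}e^{-|v-ue_1|^2/2\theta}$. We refer to (\ref{boltz})-(\ref{kdata}) as the {\sl self-similar kinetic Riemann problem}.

For general systems, self-similar limits were studied by Tzavaras \cite{Tz96} for the identity viscosity, and by Joseph and LeFloch \cite{JL1,JL2} for more general diffusion and for relaxation with rate $1/(\eps t)$. These works estimate the total variation through a decomposition into waves, and require $|U_r-U_l|$ to be small. Large data have been treated for particular viscous systems; see for instance \cite{DD} and, recently, \cite{LP}. For the Boltzmann equation with a constant mean free path, the Euler limit is known for smooth flows \cite{Nishida,Caflisch} and for flows with weak shocks \cite{Yu}. Riemann solutions of small strength are obtained, from suitably prepared data, in \cite{HWWY} and \cite{CKK}; see also the preprint \cite{Gas}. To our knowledge, neither the existence of solutions to (\ref{boltz})-(\ref{kdata}) nor their convergence was known.

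We prove both, with {\sl no restriction on the size of the data} and no assumed bound on the solutions. The method uses neither a linearization nor an expansion about the expected limit: the wave structure comes out of the proof. We stress that the factor $t$ in (\ref{boltz}) is essential to the argument, and that we make no claim about a constant mean free path.

\section{Main results}

We set $y=x/t$ and $w=v-ye_1$, so that $w_1=v_1-y$. For $f=F(x/t,v)$, equation (\ref{boltz}) reads $w_1\del_yF=Q(F)/\eps$ or, in divergence form,
\be\label{ss}
\del_y(w_1F)+F=\frac1\eps\,Q(F).
\ee
With $\vv^2=1+|v|^2$, we associate with $F$ the densities
$$
\rho=\int F\,dv,\qquad E=\int\vv^2F\,dv,\qquad m_k=\int|w|^kF\,dv,
$$
and the fluxes through the ray $x=yt$,
$$
J=\int w_1F\,dv,\quad P=\int w_1^2F\,dv,\quad q=\int w_1|w|^2F\,dv,\quad \Phi=\int w_1\vv^2F\,dv .
$$
Note that $\Phi=q+2yP+(1+y^2)J$. The collision rate and the entropy production are
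$$
A(f)=\iint|g|\,ff_*\,dv\,dv_*,\qquad
D(f)=\frac14\iiint|g|\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,dv\,dv_*\,d\sigma .
$$
Finally, we write $\beta(s)=s\log s-s$ and
$$
h(f|M)=\beta(f)-f\log M+M\ge0,\qquad H(y)=\int h\bigl(F(y,v)\,|\,M_0(y,v)\bigr)\,dv .
$$
A function is {\sl axisymmetric} if it is invariant under the rotations of $v_\perp$.

\begin{definition}\label{def}
An axisymmetric function $F=F(y,v)\ge0$ is an {\sl admissible solution} of the self-similar kinetic Riemann problem if:
\begin{itemize}
\item[(i)] $\rho$, $m_3$, $A(F)$, and $\rho\,m_4$ are locally integrable in $y$, and $\int_{-Y}^Y\rho\,m_4\,dy$ grows at most polynomially in $Y$;
\item[(ii)] (\ref{ss}) holds in the sense of distributions;
\item[(iii)] the $H$-theorem holds relative to the initial data:
\be\label{Hthm}
\int\Bigl(H+\frac1\eps D(F)\Bigr)dy\le\int v_1\Bigl(F(0,v)\log\frac{M_l}{M_r}+M_r-M_l\Bigr)dv .
\ee
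\end{itemize}
\end{definition}

We check in Section~\ref{sec-unif} that, under (i) and (ii), the fluxes and the right-hand side of (\ref{Hthm}) are well defined, and that mass, momentum, and energy are locally conserved. By (iii), the relative entropy of $f(t)=F(\cdot/t,\cdot)$ with respect to $M_0$ is $O(t)$, so the data (\ref{kdata}) are attained strongly.

Our first result gives existence and uniform bounds.

\begin{theorem}\label{th1}
For all states $U_l,U_r$ with positive density and temperature, and for every $\eps>0$, there exists an admissible solution. Moreover, there is a constant $C_0$ depending only on $U_l,U_r$ such that, for $\eps\le1$, every admissible solution satisfies
\be\label{bounds}
\begin{gathered}
\int\Bigl(H+\frac1\eps D(F)\Bigr)dy\le C_0,\qquad |J|+|\Phi|\le C_0\yy,\qquad P\le C_0\yy^2,\\
\int_{-Y}^Y(\eps\,m_3+\rho\,m_4)\,dy\le C_0\,Y^5\qquad(Y\ge1).
\end{gathered}
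\ee
\end{theorem}

Since $J$ and $\Phi$ will be seen to be monotone and $P$ convex, the fluxes have uniformly bounded variation on bounded intervals. The second result identifies the limit.

\begin{theorem}\label{th2}
Let $F^\eps$ be any family of admissible solutions with data $U_l,U_r$, and let $U$ be the classical Riemann solution, with $M_U=0$ in a vacuum. Then, for every $Y>0$,
$$
\int_{-Y}^Y\int\vv^2\,\bigl|F^\eps(y,v)-M_{U(y)}(v)\bigr|\,dv\,dy\to0\quad\mbox{ as }\eps\to0 .
$$
In addition, $\eps^{-1}\int_ID(F^\eps)\,dy\to0$ for every compact interval $I$ that contains no shock speed of $U$.
\end{theorem}

Let us describe the proof. The entropy does not control the flux of energy, which is cubic in $v$, and the fluxes do not see the particles that travel with the ray $(w_1\approx0)$. Both difficulties are handled by a single inequality of Povzner type, whose test function has an additional peak along the plane $w_1=0$ (Lemma~\ref{povzner}). Its error term involves only the flux $P$, which is bounded pointwise. Next, the right-hand side of (\ref{Hthm}) contains the unknown transfer of energy between the two half-lines. We bound this transfer by the entropy contained in any distant dyadic shell, and then sum over shells (Section~\ref{sec-unif}). Solutions are constructed in Section~\ref{sec-exist}. In the limit $\eps\to0$ (Section~\ref{sec-limit}), the fluxes converge uniformly and leave only two possible Maxwellians at each point. The entropy flux selects one of them, and an identity for a discriminant gives the wave structure.

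\section{Estimates on the collision operator}

We will need a truncated kernel in the construction. Throughout, $\chi$ denotes either the constant $1$ or
$$
\chi_n=\frac n{n+\rho}\,\one_{\{|v|^2+|v_*|^2\le n^2\}},\qquad \rho=\int f\,dv,\quad n\ge1 .
$$
We define $Q_\chi,A_\chi,D_\chi$ by replacing $|g|$ with $\chi|g|$, and we note that $\chi_n|g|\le2n^2/(n+\rho)$. Recall that $(v,v_*,\sigma)\mapsto(v',v'_*,\hat g)$, with $\hat g=g/|g|$, is a measure-preserving involution, and that
$$
\int Q_\chi(f)\,\psi\,dv=\frac12\iint\chi|g|\,[\psi]\,ff_*,\qquad[\psi]:=\int(\psi'+\psi'_*-\psi-\psi_*)\,d\sigma .
$$
We also set $N_\chi=\iint\chi\,(|w|^4+|w_*|^4)\,ff_*$, so that $N_1=2\rho\,m_4$.

The first lemma is a variant of Povzner's inequality \cite{Povzner}.

\begin{lemma}\label{povzner}
There are absolute constants $K,c,C>0$ and $\delta\in(0,1)$ such that the function
$$
\varphi(w)=|w|^3+K\zeta(w),\qquad\zeta(w)=|w_\perp|^3\min\bigl(1,\delta|w_\perp|/|w_1|\bigr),
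$$
satisfies, for all $y\in\RR$ and all axisymmetric $f\ge0$ with $\vv^4f\in L^1$,
\begin{align}
\int Q_\chi(f)\,\varphi(w)\,dv&\le-c\,N_\chi+C\,P^2,\label{pov1}\\
\int Q(f)\,\varphi(w)\,dv&\le-c\,\rho\int_{|v|\ge2|y|}|v|^4f\,dv+C\,E\,P.\label{pov2}
\end{align}
Moreover, $\varphi$ is locally Lipschitz, $\varphi\le C|w|^3$, $|\nabla\varphi|\le C|w|^2$, and $\del_{w_1}(w_1\varphi)\ge|w|^3$.
\end{lemma}

\begin{proof}
The last assertions are immediate, since $w_1\zeta$ is non-decreasing in $w_1$. Let $R^2=|w|^2+|w_*|^2$. If $w_*=0$ and $|w|=1$, then $|w'|^2$ and $|w_*'|^2$ are uniformly distributed on $[0,1]$, so $[|w|^3]=-1/5$. By continuity and homogeneity, there is $C_*>0$ such that, for all $w,w_*$,
$$
|g|\,[|w|^3]\le-\tfrac1{10}R^4+C_*|w|^2|w_*|^2 .
$$
The component $w_1'$ is uniformly distributed on an interval of length $|g|$ contained in $[-R,R]$, and so is $w'_{*1}$. Therefore
$$
|g|\int(\zeta'+\zeta'_*)\,d\sigma\le2R^3\int_{-R}^R\min(1,\delta R/|s|)\,ds=4\delta\,(1+|\log\delta|)\,R^4 .
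$$
Let $\Gamma=\{|w_1|\le\delta|w_\perp|\}$. The reflection $w_{*\perp}\mapsto-w_{*\perp}$ preserves $\chi$, $f_*$, $R$, and $\zeta_*$. The mean of $|g|$ over this reflection is at least $\max(|w_\perp|,|w_{*\perp}|)$. Hence the mean of $|g|(\zeta+\zeta_*)$ is at least
$$
\tfrac14\bigl(|w|^4\one_\Gamma(w)+|w_*|^4\one_\Gamma(w_*)\bigr).
$$
If $w\in\Gamma$ we use $C_*|w|^2|w_*|^2\le\frac1{20}R^4+5C_*^2|w|^4$, and similarly if $w_*\in\Gamma$. If neither lies in $\Gamma$, then $|w|^2|w_*|^2\le4\delta^{-4}w_1^2w_{*1}^2$. We take $K=20\,C_*^2$, and then $\delta$ so small that $4K\delta(1+|\log\delta|)\le1/40$. The mean $\mathcal G$ of $|g|[\varphi]$ over the reflection then satisfies
\be\label{pair}
\mathcal G\le-\tfrac1{40}R^4+C\,w_1^2w_{*1}^2 ,
\ee
and (\ref{pov1}) follows by integration.

For (\ref{pov2}), it suffices to show that
$$
\mathcal G\le-c\,\bigl(|v|^4\one_{|v|\ge2|y|}+|v_*|^4\one_{|v_*|\ge2|y|}\bigr)+C\,\bigl(|v|^2w_{*1}^2+|v_*|^2w_1^2\bigr).
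$$
Since $|w|\ge|v|/2$ for $|v|\ge2|y|$, and $|w_1|\le3|v|$ for $|v|\ge|y|/2$, this follows from (\ref{pair}) unless both $|v|$ and $|v_*|$ are less than $|y|/2$. In that case the indicator functions vanish, and the Lipschitz bound on $\varphi$ gives $|g|[\varphi]\le CR^2|g|^2\le Cy^2(|v|^2+|v_*|^2)$. We conclude by noting that $y^2\le4\min(w_1^2,w_{*1}^2)$.
\end{proof}

We will use the following change of variables, familiar from \cite{ADVW}. For fixed $v$ and $\sigma$, the map $v_*\mapsto v'$ is one-to-one where $\sigma\cdot\hat g\ne1$, its Jacobian is $(1-\sigma\cdot\hat g)/8$, and $|v'-v|^2=|g|^2(1-\sigma\cdot\hat g)/2$. Thus, for $\psi\ge0$,
\be\label{cov}
\iint_{\sigma\cdot\hat g\le1/2}\psi(v')\,dv_*\,d\sigma\le16\int\psi,\qquad\mbox{and } |g|\le2|v'-v|\mbox{ on this set.}
\ee
The same holds for $v'_*$ on the set $\sigma\cdot\hat g\ge-1/2$.

The idea behind (a) below, to control collisions with small $|g_1|$ by the entropy production, goes back to \cite{AN,Cercignani}.

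\begin{lemma}\label{prod}
Let $f\ge0$.

{\rm(a)} With $\Lambda=\int|w_1|f\,dv$, one has $A_\chi\le4\kappa\,\rho\,\Lambda+8D_\chi/\log\kappa$ for all $\kappa\ge2$.

{\rm(b)} For $\alpha\in(0,1)$ there is $C_\alpha>1$ with the following property. If $\rho\le1/\alpha$, and if $f\ge\alpha$ on a subset of $\{|v|\le1/\alpha\}$ of measure $\alpha$, then
$$
\int_{f\ge C_\alpha}\vv\,f\log f\,dv\le C_\alpha\,D(f).
$$
\end{lemma}

\begin{proof}
(a) Since $g'=v'-v_*'=|g|\sigma$, we have $A_\chi=2\iiint\chi|g_1'|ff_*$. The set $ff_*\le\kappa f'f'_*$ contributes at most $2\kappa\iint\chi|g_1|ff_*\le4\kappa\rho\Lambda$. On its complement we use $|g_1'|\le|g|$ and
$$
ff_*\le\frac2{\log\kappa}\,(ff_*-f'f'_*)\log\frac{ff_*}{f'f'_*}.
$$

(b) Fix $v$. The pairs $(v_*,\sigma)$ with $f_*\ge\alpha$, $|g|\ge c_\alpha\vv$, and $|\sigma\cdot\hat g|\le1/2$ form a set of measure at least $\alpha/4$, provided $c_\alpha>0$ is small. By (\ref{cov}), those with $f'+f'_*>256/\alpha^2$ have measure at most $\alpha/8$. On the remaining ones, if $f(v)$ is large enough in terms of $\alpha$, the integrand of $D$ is at least $\frac14\alpha\,c_\alpha\vv f\log f$.
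\end{proof}

We record a standard continuity property. Suppose that $f_j,f\ge0$ have finite mass and energy, and that
\be\label{narrow}
\int f_j\psi\,dv\to\int f\psi\,dv\quad\mbox{ for all continuous }\psi=O(\vv^2).
\ee
Let the kernel attached to $f_j$ be $\chi=1$, or $\chi=\chi_{n_j}$ with $n_j\to\infty$. Then $f_j\otimes f_j\to f\otimes f$ as measures, and therefore, for bounded continuous $\psi$,
\be\label{cont}
\begin{gathered}
A_\chi(f_j)\to A(f),\qquad\int Q_\chi(f_j)\,\psi\to\int Q(f)\,\psi,\\
2\rho\,m_4\le\liminf N_\chi(f_j),\qquad D(f)\le\liminf D_\chi(f_j).
\end{gathered}
\ee
The last inequality holds because $(X-X')\log(X/X')$ is convex and homogeneous of degree one, so that its integral is lower semicontinuous under the weak convergence of the pair of measures $(\chi|g|f_jf_{j*},\,\chi|g|f_j'f_{j*}')$. For fixed $n$ one has likewise $\int Q_{\chi_n}(f_j)\psi\to\int Q_{\chi_n}(f)\psi$, since the discontinuity set of $\chi_n$ is negligible.

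The next lemma uses two known facts. First, if $0<\int\vv^2f<\infty$ and $D(f)=0$, then $f$ is a Maxwellian \cite{CIP}. Second, by the theorem of Lions \cite{Lions} in the form given by Bouchut and Desvillettes \cite{BD},
\be\label{gain}
\|\nabla Q^+(f)\|_{L^2(\RR^3)}\le C\,\|\vv^2f\|_{L^2(\RR^3)}^2\qquad\mbox{for }\vv f\in L^1,\ \vv^2f\in L^2 .
\ee

\begin{lemma}\label{equil}
Let $f_k\ge0$ be axisymmetric, with $\int f_k\ge c>0$, $\int(\vv^4+|\log f_k|)f_k\le C$, and $D(f_k)\to0$. Then, along a subsequence and for some state $U$ with $\rho,\theta>0$,
$$
d(f_k,M_U):=\int\Bigl(\vv^3|f_k-M_U|+\vv\,|\beta(f_k)-\beta(M_U)|\Bigr)dv\to0 .
$$
\end{lemma}

\begin{proof}
A subsequence converges weakly in $L^1$, and in the sense (\ref{narrow}). By (\ref{cont}) its limit is an axisymmetric Maxwellian $M_U$. The function $f_k$ differs from $f_k\one_{\{|v|\le R,\,f_k\le R\}}$ by a term that is small in $L^1(\vv\,dv)$, uniformly in $k$, for $R$ large. By (\ref{gain}), the sequence $Q^+(f_k)$ is thus relatively compact in $L^1$. Also, $\|Q(f_k)\|_{L^1}^2\le CA(f_k)D(f_k)\to0$, and $\nu_k=|\cdot|*f_k$ converges pointwise to a positive function. Hence $f_k=(Q^+(f_k)-Q(f_k))/\nu_k$ converges a.e.\ along a subsequence, and so $f_k\to M_U$ in $L^1(\vv^3dv)$.

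Lemma~\ref{prod}(b) now applies for large $k$ with a fixed $\alpha$, and we may take $C_\alpha>\max M_U$. It shows that the integral of $\vv|\beta(f_k)|$ over $\{f_k\ge C_\alpha\}$ tends to zero. On the complement we use
\be\label{betalow}
\beta(s)\ge-|v|^2s-e^{-|v|^2}\qquad(s\ge0),
\ee
which gives $|\beta(f_k)|\le C\vv^2f_k+e^{-|v|^2}$, and we apply Vitali's theorem.
\end{proof}

\section{Balance laws and uniform estimates}\label{sec-unif}

Let $I$ be a compact interval. We call an axisymmetric $F\ge0$ a {\sl regular solution} on $I$ if it solves
\be\label{sschi}
\del_y(w_1F)+F=\frac1\eps\,Q_\chi(F)
\ee
in the sense of distributions, if $(\vv^3+|\log F|)F$ and $\vv^3Q_\chi^\pm(F)$ are integrable on $I\times\RR^3$, and if $m_4$ is finite a.e. Since
\be\label{Qint}
\int\vv^3Q^\pm_\chi(F)\,dv\le C_I\,(A_\chi+N_\chi),
\ee
admissible solutions are regular on every $I$.

By (\ref{sschi}), the function $w_1F$ belongs to $W^{1,1}(I;L^1(\vv^3dv))$; this does not use the integrability of $F\log F$. For a.e.\ $v$, it is absolutely continuous in $y$, and it vanishes at $y=v_1$ when $v_1\in I$, because $F(\cdot,v)\in L^1$. We may therefore multiply (\ref{sschi}) by a test function $\psi(w)$ of at most cubic growth and obtain
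$$
\frac d{dy}\int w_1\psi F\,dv+\int\del_{w_1}(w_1\psi)\,F\,dv=\frac1\eps\int Q_\chi(F)\,\psi\,dv .
$$
The collision invariants give the conservation laws
\be\label{cons}
J'=-\rho,\qquad P'=-2J,\qquad q'=-(m_2+2P),\qquad\Phi'=-E .
\ee
For $W=\int w_1\varphi(w)F\,dv$, Lemma~\ref{povzner} gives $|W|\le Cm_4$ and
\begin{align}
\eps W'+\eps\,m_3+c\,N_\chi&\le C\,P^2,\label{W1}\\
\eps W'+c\,\rho\int_{|v|\ge2|y|}|v|^4F\,dv&\le C\,E\,P\qquad(\mbox{if }\chi=1).\label{W2}
\end{align}

Regular solutions also satisfy the local entropy inequality. The truncation argument below is modeled on the one of Lu \cite{Lu} for the homogeneous equation.

\begin{lemma}\label{entropy}
Let $F$ be a regular solution on $I$, and set $S=\int w_1\beta(F)\,dv$. Let $y_1<y_2$ be points of $I$ such that $w_1F\log F$ is integrable over $\{w_1>0\}$ at $y_1$ and over $\{w_1<0\}$ at $y_2$. Then
\be\label{locent}
S(y_2)-S(y_1)+\int_{y_1}^{y_2}\Bigl(\int\beta(F)\,dv+\frac1\eps D_\chi(F)\Bigr)dy\le0 .
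\ee
\end{lemma}

\begin{proof}
For $k\ge1$ set $\beta_k(s,v)=\int_0^s\log\bigl(\min(r,k)+k^{-1}e^{-|v|^2}\bigr)dr$. Then $\beta_k\to\beta$ and
$$
-|v|^2s-e^{-|v|^2}\le\beta_k(s,v)\le s\log(1+s).
$$
With $G=\min(F,k)+k^{-1}e^{-|v|^2}$, the chain rule gives
$$
\del_y\bigl(w_1\beta_k(F)\bigr)+\beta_k(F)=\eps^{-1}Q_\chi(F)\log G .
$$
No term arises at $y=v_1$, since $|w_1\beta_k(F)|\le C_k\vv^2|w_1F|$ vanishes there. We integrate over $[y_1,y_2]\times\RR^3$ and let $k\to\infty$. On the left-hand side, Fatou's lemma applies to the outgoing boundary terms, and dominated convergence to the other terms. On the right-hand side,
$$
-\int Q_\chi(F)\log G\,dv=\frac12\iiint_{FF_*>F'F'_*}\chi|g|\,(FF_*-F'F'_*)\log\frac{GG_*}{G'G'_*} .
$$
The integrand converges pointwise to that of $D_\chi$. To apply Fatou's lemma, it remains to dominate
$$
\chi|g|\,X,\qquad X:=FF_*\log^+\frac{G'G'_*}{GG_*},
$$
by an integrable function independent of $k$.

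Put $\widetilde F=F+e^{-|v|^2}\ge G$, and note that $G\le2k$. We use $\log^+z\le z$. If $F,F_*\le k$, then $GG_*\ge FF_*$, and $X\le\widetilde F'\widetilde F'_*$. If $F,F_*>k$, then $X\le FF_*\log4$. If $F>k\ge F_*$, then $X\le2F\min(\widetilde F',\widetilde F'_*)$, and the last case is symmetric. The first two bounds are integrable against $\chi|g|$, because $A_\chi(F)$ and $E$ are integrable on $I$. For the third, we apply (\ref{cov}) to $v'$ on $\{\sigma\cdot\hat g\le0\}$ and to $v'_*$ on $\{\sigma\cdot\hat g\ge0\}$. This shows that $\iiint\chi|g|F\min(\widetilde F',\widetilde F'_*)$ is at most $64\,A(\widetilde F)$ if $\chi=1$, and at most $Cn^2(1+\rho)$ if $\chi=\chi_n$. Both are integrable on $I$.
\end{proof}

From now on, constants $c,C$ depend only on $U_l,U_r$ unless stated otherwise. For $1\le L<\infty$ we also consider (\ref{sschi}) on $I_L=[-L,L]$, with the inflow conditions
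\be\label{inflow}
F(-L,v)=M_l(v)\ \mbox{ for }v_1>-L;\qquad F(L,v)=M_r(v)\ \mbox{ for }v_1<L .
\ee
Outgoing particles contribute to $J$, $\Phi$, and $W$ with a favorable sign. So (\ref{cons}) implies that any regular solution of this problem satisfies
\be\label{crude}
|J|+|\Phi|+\int_{I_L}E\,dy\le CL,\qquad P\le CL^2,\qquad W(-L)\le CL^4,\qquad W(L)\ge-CL^4 .
\ee
(For $P$, use $P\le2E+2y^2\rho$ on average, and then $P'=-2J$.) The outgoing flux of $\vv^2F$ is also at most $CL$.

Such a solution satisfies (\ref{Hthm}) on $I_L$, with $D_\chi$ in place of $D$. Indeed, take (\ref{locent}) on $I_L$, and add the conservation laws for $M_l-F\log M_l$ on $[-L,0]$ and for $M_r-F\log M_r$ on $[0,L]$. The terms at $y=0$ form the right-hand side of (\ref{Hthm}). The terms at $y=\pm L$ are outgoing fluxes of $h\ge0$, and can be dropped.

\begin{proposition}\label{apriori}
There are constants $C_0,Y_*$ depending only on $U_l,U_r$ with the following property. Let $\eps\le1$ and $2Y_*\le L\le\infty$. Let $F$ be a regular solution of (\ref{ss}) and (\ref{inflow}) on $I_L$ if $L<\infty$, or an admissible solution if $L=\infty$. Then (\ref{bounds}) holds on $I_L$, and
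\be\label{far}
-J/y\ge1/C_0,\qquad\rho\ge1/C_0\qquad\mbox{ for a.e.\ $y$ with }Y_*\le|y|\le L .
\ee
\end{proposition}

\begin{proof}
Let $L\ge1$ be arbitrary for the moment, and set
$$
\KK=1+|J(0)|+P(0)+|\Phi(0)|,\qquad Y_0=C_1\KK^{1/3},
$$
with $C_1\ge1$ to be chosen. Since $\log(M_l/M_r)$ is a combination of $1,v_1,|v|^2$, and since $\lambda f\le h(f|M)+(e^\lambda-1)M$ for all $\lambda\in\RR$, we have
\be\label{HK}
\int_{I_L}\Bigl(H+\frac1\eps D\Bigr)dy\le C\KK,\qquad E\le C(1+H).
\ee
Our goal is to bound $\KK$. In Steps 1 to 3 we assume that $L\ge2Y_0$.

{\sl Step 1: the far field.} For $y>0$ let $r=-J/y$ and $j=\int v_1F\,dv$. Then $r'=j/y^2$ and $\rho=r+j/y$. From $j^2\le\rho E$ we get $|j|\le\sqrt{|r|E}+E/y$, so
$$
|r'|\le(1+|r|)\,\gamma,\qquad\gamma:=\sqrt E/y^2+E/y^3 .
$$
By (\ref{HK}) and the Cauchy-Schwarz inequality,
$$
\int_{Y_0}^L\gamma\,dy\le C\bigl(Y_0^{-1}+\KK^{1/2}Y_0^{-3/2}+\KK\,Y_0^{-3}\bigr)\le C/C_1 .
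$$
If $L=\infty$, then $r(y)\to\rho_r$ as $y\to\infty$, because $J'=-\rho$ and $|\rho-\rho_r|\le\eta+C_\eta H$ for every $\eta>0$. If $L<\infty$, the particles leaving through $y=L$ have $|v|\ge L$, so their mass flux is at most $C/L$, and $r(L)=\rho_r+O(1/L)$. By Gronwall's lemma, we can fix $C_1$ so that $\rho_r/2\le r\le2\rho_r$ on $[Y_0,L]$. We argue likewise for $y<0$.

The mean of $P\le2E+2y^2\rho$ over $[Y_0,2Y_0]$ is now at most $C(\KK/Y_0+Y_0^2)\le CY_0^2$, and the same is true on the left. Using $P'=-2J$, the convexity of $P$, and $J^2\le\rho P$, we obtain
\be\label{step1}
\begin{gathered}
|J|\le C(|y|+Y_0),\qquad P\le C(|y|+Y_0)^2\qquad\mbox{ on }I_L,\\
-J/y\ge c,\qquad\rho\ge c\qquad\mbox{ for }Y_0\le|y|\le L .
\end{gathered}
\ee

{\sl Step 2: the flux $W$.} By (\ref{W1}), (\ref{step1}), and $|W|\le Cm_4$,
$$
\eps W'\le-c\,\one_{|y|\ge Y_0}|W|+C(|y|+Y_0)^4 .
$$
If $L<\infty$, then $W(-L)\le CL^4$. If $L=\infty$, then $W$ is polynomially bounded along a sequence tending to $-\infty$, by (i) and $\rho\ge c$. In both cases, integrating from the left gives $W\le Cy^4$ on $[-L,-Y_0]$. It follows that $W(Y_0)\le CY_0^5/\eps$, and then, for $2Y_0\le y\le L$,
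$$
W(y)\le C\,Y_0^5\,\eps^{-1}e^{-cY_0/\eps}+Cy^4\le Cy^4 .
$$
Integrating from the right gives the corresponding lower bounds. Thus
\be\label{step2}
|W(y)|\le Cy^4\qquad\mbox{ for }2Y_0\le|y|\le L .
\ee

{\sl Step 3: the transfer of energy.} Let $2Y_0\le Y\le L/2$ and $\Sigma_Y=\{Y\le|y|\le2Y\}$. We integrate (\ref{W2}) over each half of $\Sigma_Y$, and use (\ref{step1}) and (\ref{step2}):
$$
\int_{\Sigma_Y}\int_{|v|\ge2|y|}|v|^4F\,dv\,dy\le CY^4+CY^2\int_{\Sigma_Y}E\,dy .
$$
On $\Sigma_Y$ we have
$$
|\Phi|\le3|y|\,E+\frac C{|y|}\int_{|v|\ge2|y|}|v|^4F\,dv .
$$
Since $\Phi$ is monotone, $|\Phi(0)|\le|\Phi(y)|+|\Phi(-y)|$. Averaging over $y\in[Y,2Y]$ gives $|\Phi(0)|\le CY^2+C\int_{\Sigma_Y}E\,dy$. With (\ref{HK}) and (\ref{step1}), this yields
\be\label{step3}
\KK\le CY^2+C\int_{\Sigma_Y}H\,dy .
\ee

{\sl Step 4: conclusion.} Let $m\ge1$ be an integer. If $L\ge2^{m+1}Y_0$, we sum (\ref{step3}) over $Y=2^iY_0$, $1\le i\le m$. By (\ref{HK}),
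$$
m\,\KK\le C\,4^m\,Y_0^2+C_2\,\KK,
$$
where $C_2$ depends only on the data. We fix $m\ge2C_2$ and obtain $\KK\le CY_0^2$. If instead $L<2^{m+1}Y_0$, then (\ref{crude}) gives $\KK\le CL^2\le CY_0^2$. In either case $\KK\le C\KK^{2/3}$. Hence $\KK\le C$, and $Y_0\le Y_*$ for a constant $Y_*$.

For $L\ge2Y_*$, the asserted bounds follow from (\ref{HK}), (\ref{step1}), and $\Phi'=-E$, and from (\ref{W1}) integrated over $[-Y,Y]$ with the help of (\ref{step2}).
\end{proof}

\section{Existence of self-similar solutions}\label{sec-exist}

In our setting, velocity averaging is elementary. Suppose that $F_j\ge0$ converges to $F$ weakly in $L^1(I\times\RR^3)$, that $\vv^3F_j$ is bounded in $L^1$, and that $\del_y(w_1F_j)$ is bounded in the space of measures. If $\psi(y,v)$ is smooth, with compact support in $\{w_1\ne0\}$, then $\int F_j\psi\,dv$ is bounded in $BV(I)$. Large velocities and a small neighborhood of $\{w_1=0\}$ contribute little in $L^1$, uniformly in $j$. Consequently,
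\be\label{aver}
\int F_j\psi\,dv\to\int F\psi\,dv\ \mbox{ in }L^1(I),\qquad\mbox{for all continuous }\psi(v)=O(\vv^2).
\ee
Along a subsequence, $F_j(y,\cdot)\to F(y,\cdot)$ in the sense (\ref{narrow}) for a.e.\ $y$.

\begin{lemma}\label{trunc}
For all $\eps>0$, $n\ge1$, and $1\le L<\infty$, the problem (\ref{sschi}), (\ref{inflow}) with $\chi=\chi_n$ has a regular solution on $I_L$.
\end{lemma}

\begin{proof}
Set $M=e^{-|v|^2}$ and $\TT f=f+Q_{\chi_n}(f)/(2n^2)$. We first show that, for $f\ge0$,
\be\label{Tent}
\TT f\ge0,\qquad\int h(\TT f|M)\,dv\le\int h(f|M)\,dv,
\ee
by the argument used by McKean \cite{McKean} for Wild sums. Let $\tau=\rho\,\chi_n|g|/(2n^2)\in[0,1]$ and
$$
\Pi(v,v_*)=\int\bigl((1-\tau)ff_*+\tau f'f'_*\bigr)d\sigma .
$$
Both marginals of $\Pi$ equal $\rho\,\TT f$, so $\TT f\ge0$. The subadditivity of the entropy and Jensen's inequality give
$$
2\rho\int\TT f\log\TT f\le\iint\Pi\log\Pi\le\iint ff_*\log(ff_*)=2\rho\int f\log f .
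$$
Since $\TT$ preserves mass and energy, (\ref{Tent}) follows.

Let $\lambda=2n^2/\eps$. Given $G=G(y,v)$, we define $F=\mathcal SG$ as the solution of $w_1\del_yF+\lambda F=\lambda\TT G$ with the conditions (\ref{inflow}). For $y<v_1$ it is
$$
F(y,v)=\Bigl(\frac{v_1-y}{v_1+L}\Bigr)^\lambda M_l(v)+\int_{-L}^y\frac{\lambda\,(v_1-y)^\lambda}{(v_1-s)^{\lambda+1}}\,\TT G(s,v)\,ds,
$$
and a symmetric formula holds for $y>v_1$. These are convex combinations. By Jensen's inequality, Fubini's theorem, and (\ref{Tent}),
$$
(1+\lambda)\iint h(F|M)\,dv\,dy\le C_L+\lambda\iint h(G|M)\,dv\,dy,
$$
where $C_L=\int\bigl((v_1+L)_+\,h(M_l|M)+(L-v_1)_+\,h(M_r|M)\bigr)dv$.

Let $\CC_0$ be the set of axisymmetric $G\ge0$ such that $\iint h(G|M)\le C_L$ and $G\le M_l+M_r$ for $|v|>n$. It contains the function equal to $M_l$ for $y<v_1$ and to $M_r$ for $y>v_1$. It is convex, weakly compact in $L^1$, and invariant under $\mathcal S$. Moreover, $\del_y(w_1F)=\lambda\TT G-(1+\lambda)F$ has $L^1$ norm at most some constant $C'$ for $G\in\CC_0$. So $\mathcal S$ maps $\CC_0$ into the convex, weakly compact set
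$$
\CC=\bigl\{G\in\CC_0\ :\ \del_y(w_1G)\mbox{ is a measure of total variation at most }C'\bigr\}.
$$
The weak topology of $\CC$ is metrizable. By (\ref{aver}) and the remark following (\ref{cont}), $\TT$ is weakly continuous on $\CC$; here we use that $\|\TT G(y)\|_{L^1}=\|G(y)\|_{L^1}$, and that $\TT\CC$ is weakly relatively compact by (\ref{Tent}). Hence $\mathcal S$ is weakly continuous too, and it has a fixed point by the Schauder-Tychonoff theorem. The fixed point solves (\ref{sschi}). It is regular because $Q^\pm_{\chi_n}(F)$ vanishes for $|v|>n$ and has integral at most $2n^2\rho$.
\end{proof}

The following compactness property will be used twice.

\begin{lemma}\label{stab}
Fix $\eps>0$ and a compact interval $I$. Let $F_j$ be regular solutions on $I$, with $\chi=1$ or with $\chi=\chi_{n_j}$, $n_j\to\infty$. Assume that
$$
\int_I\Bigl(\int(\vv^3+|\log F_j|)F_j\,dv+D_\chi(F_j)+N_\chi(F_j)\Bigr)dy\le C .
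$$
Then $A_\chi(F_j)$ is bounded in $L^1(I)$. If in addition $\inf_{y\in I}\int|w_1|\vv^3F_j\,dv\le C$, then a subsequence converges weakly in $L^1$ to a regular solution $F$ of (\ref{ss}). The integrals over $I$ of $H$, $D$, $m_3$, and $N_\chi$ are lower semicontinuous along it, and
\be\label{traces}
\int w_1\psi F_j\,dv\to\int w_1\psi F\,dv\quad\mbox{ for every }y\in I\mbox{ and continuous }\psi(v)=O(\vv^2).
\ee
\end{lemma}

\begin{proof}
Constants may depend here on $\eps$ and $I$. Let $\Lambda_j=\int|w_1|F_j\,dv$, which is bounded in $L^1(I)$. By (\ref{sschi}) and Lemma~\ref{prod}(a) with $\kappa=2$,
$$
|\Lambda_j'|\le\rho_j+2A_\chi(F_j)/\eps\le C\rho_j\Lambda_j+C\bigl(\rho_j+D_\chi(F_j)\bigr).
$$
Gronwall's lemma gives $\sup_I\Lambda_j\le C$. The functions $F_j$, and hence $\rho_j$, are equi-integrable. Using Lemma~\ref{prod}(a) again, now with $\kappa$ large, we see that $A_\chi(F_j)$ is bounded in $L^1(I)$ and equi-integrable.

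By (\ref{Qint}), $\vv^3\del_y(w_1F_j)$ is bounded in $L^1$, so $\sup_I\int|w_1|\vv^3F_j\,dv\le C$. We extract a weak limit $F$ and apply (\ref{aver}) and (\ref{cont}). For $\psi\in C_c^\infty(\RR^3)$, the function $\int Q_\chi(F_j)\psi\,dv$ converges to $\int Q(F)\psi\,dv$ for a.e.\ $y$. It is bounded by $CA_\chi(F_j)$, so it converges in $L^1(I)$. Thus $F$ solves (\ref{ss}), and $\int w_1\psi F_j\,dv$ converges in $W^{1,1}(I)$. The bound on $\int|w_1|\vv^3F_j\,dv$ extends this to (\ref{traces}).

Lower semicontinuity follows from convexity for $H$ and $m_3$, and from (\ref{cont}) and Fatou's lemma for $D$ and $N_\chi$. Also $A(F)\in L^1(I)$, so $F$ is regular by (\ref{Qint}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
The bounds are contained in Proposition~\ref{apriori}. For existence we may assume $\eps\le1$, since dividing $F$, $M_l$, $M_r$ by $\eps$ reduces the problem to $\eps=1$.

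Fix $L\ge2Y_*$ and let $F_n$ be given by Lemma~\ref{trunc}. By (\ref{crude}), by (\ref{Hthm}) on $I_L$, and by (\ref{W1}) integrated over $I_L$, the first hypothesis of Lemma~\ref{stab} holds uniformly in $n$. Hence $A_\chi(F_n)$ is bounded in $L^1$, and so is $\vv^3\del_y(w_1F_n)$, by (\ref{Qint}). Integrating in $y$ from the inflow side, for each $v$, gives the second hypothesis. The limit $F_L$ is a regular solution of (\ref{ss}), and it satisfies (\ref{inflow}) by (\ref{traces}).

Now let $L\to\infty$. By Proposition~\ref{apriori}, the functions $F_L$ satisfy the first hypothesis of Lemma~\ref{stab} on each interval $[-Y,Y]$ with $Y\ge2Y_*$. They satisfy the second one too, since $\rho+m_4$ is bounded in $L^1(Y_*,2Y_*)$ by (\ref{bounds}) and (\ref{far}). A diagonal subsequence converges to a solution of (\ref{ss}) on the whole line, with property (i). The inequality (\ref{Hthm}) passes to the limit by lower semicontinuity and by (\ref{traces}) at $y=0$.
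\end{proof}

\section{The fluid limit}\label{sec-limit}

We now prove Theorem~\ref{th2}. Let $F_k$ be admissible solutions with $\eps_k\to0$. Since the classical Riemann solution is unique, it suffices to prove the conclusions along a subsequence. The index $k$ marks the moments of $F_k$.

\medskip
{\sl Step 1: convergence of the fluxes.} On bounded intervals, $\rho_k$ is equi-integrable by the bound on $H$, and $m_{2,k}$ is bounded in $L^2$ because $m_2^2\le\rho\,m_4$. So $E_k$ is locally equi-integrable. By (\ref{bounds}) and (\ref{cons}), a subsequence of $(J_k,P_k,q_k,\Phi_k)$ converges locally uniformly to absolutely continuous functions $(J,P,q,\Phi)$, with
\be\label{limflux}
J'\le0,\qquad P'=-2J,\qquad q'\le-3P\le0 .
\ee
By (\ref{far}), the set $\{J=0\}$ is a non-empty compact interval $[y_-,y_+]$, possibly a point. We study the half-line $\Omega=(-\infty,y_-)$, on which $J>0$. The half-line $(y_+,\infty)$ is treated by the symmetry $(y,v_1)\mapsto(-y,-v_1)$.

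\medskip
{\sl Step 2: the two branches.} For $y\in\Omega$, let $\MM(y)$ be the set of states with $\rho,\theta>0$ whose Maxwellian has the fluxes $J(y),P(y),q(y)$. For such a state we set
$$
\xi=u-y,\qquad a=\rho\,\xi^2,\qquad Z=3a-5p .
$$
Then $J=\rho\xi$, $P=a+p$, and $q=\xi(a+5p)$. Therefore
\be\label{branch}
\begin{gathered}
Z^2=\Delta:=25P^2-16Jq,\\
a=\frac{5P+Z}8,\qquad p=\frac{3P-Z}8,\qquad\rho=\frac{J^2}a,\qquad\xi=\frac aJ .
\end{gathered}
\ee
So $\MM(y)$ has at most two elements, corresponding to $Z=\pm\sqrt\Delta$. The sign of $Z$ is that of $\xi-c_s$, where $c_s=\sqrt{5\theta/3}$ is the sound speed. The entropy flux $\int w_1\beta(M_U)\,dv$ equals $-\frac J2\log(a^5p^3)$ plus a function of $J$ alone. When both states exist, differentiation in $Z$ shows that their entropy fluxes $S^\pm$ satisfy
\be\label{gap}
S^+-S^-=16JP\int_0^{\sqrt\Delta}\frac{z^2\,dz}{(25P^2-z^2)(9P^2-z^2)}\ge c\,\frac{J\,\Delta^{3/2}}{P^3}.
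\ee

\medskip
{\sl Step 3: strong convergence.} On a compact interval $I\subset\Omega$ we have $\rho_k\ge J_k^2/P_k\ge c_I>0$ for large $k$. So by (\ref{bounds}),
$$
X_k(y)=\int(\vv^4+|\log F_k|)F_k\,dv
$$
is bounded in $L^1(I)$. Since $\int D(F_k)\,dy\le C_0\eps_k$, we may assume that $D(F_k(y))\to0$ a.e. Let
$$
d_k(y)=\min\Bigl(1,\inf_{U\in\MM(y)}d\bigl(F_k(y),M_U\bigr)\Bigr).
$$
Lemma~\ref{equil} shows that $d_k\one_{\{X_k\le R\}}\to0$ a.e.\ on $I$, for each $R$. The set $\{X_k>R\}\cap I$ has measure at most $C_I/R$. Hence $d_k\to0$ in measure on $I$, and a.e.\ on $\Omega$ along a subsequence. In particular, for a.e.\ $y\in\Omega$, the set $\MM(y)$ is non-empty and the sequence $S_k(y)$ is eventually bounded.

By Lemma~\ref{prod}(b), $\vv F_k\log F_k$ is integrable in $v$ for a.e.\ $y$. So Lemma~\ref{entropy} applies to all $y_1<y_2$ outside a null set. With (\ref{betalow}) and $\Phi_k'=-E_k$, it shows that $S_k+\Phi_k-\pi^{3/2}y$ is non-increasing outside a null set. By Helly's theorem, a subsequence of $S_k$ converges a.e.\ on $\Omega$ to a function $S$, which is the sum of a non-increasing function and a continuous one.

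By (\ref{gap}), an element of $\MM(y)$ is determined by its entropy flux. We conclude that, for a.e.\ $y\in\Omega$, there is $U(y)\in\MM(y)$, with entropy flux $S(y)$, such that $d(F_k(y),M_{U(y)})\to0$. Since $E_k$ is locally equi-integrable, $\vv^2(F_k-M_U)\to0$ in $L^1((-Y,y_-)\times\RR^3)$ for every $Y$. Passing to the limit in (\ref{cons}), we find
\be\label{limcons}
J'=-\rho,\qquad P'=-2J,\qquad q'=-(3a+5p)\qquad\mbox{ on }\Omega .
\ee

\medskip
{\sl Step 4: the wave structure.} The functions $P$ and $q$ are non-increasing and a.e.\ positive on $\Omega$, hence positive. So $0\le\Delta<25P^2$ on $\Omega$. The state with $Z=-\sqrt\Delta$ is thus defined everywhere on $\Omega$, and it is continuous, as is $S^-$. By (\ref{branch}), $\rho$, $a$, and $p$ are locally bounded, so $J,P,q$ are locally Lipschitz. From (\ref{limcons}) and $\rho q=J(a+5p)$ we obtain
\be\label{disc}
\Delta'=-100PJ+16\rho q+16J(3a+5p)=-12\,J\,Z .
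\ee

Consider a connected component of $\{\Delta>0\}\cap\Omega$. There, $S-S^-$ vanishes where $Z<0$, and by (\ref{gap}) it is locally bounded away from zero where $Z>0$. On the other hand, $S-S^-$ has one-sided limits at each point, and all its jumps are downward. It follows that the sign of $Z$ is constant on each side of any point, in a small neighborhood, and that it can only change from $+$ to $-$. So it changes at most once in the component.

By (\ref{disc}), $\Delta$ decreases where $Z>0$ and increases where $Z<0$. Therefore a component in which $Z$ takes positive values extends to $-\infty$, and a component in which $Z$ takes negative values extends to $y_-$. By (\ref{bounds}) and Fatou's lemma, $\int h(M_{U(y)}|M_l)\,dv$ is integrable near $y=-\infty$. So $U(y)\to U_l$ along a sequence tending to $-\infty$, on which $Z>0$. Altogether, there are $-\infty<s_1\le s_2\le y_-$ such that
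$$
Z>0\ \mbox{ on }(-\infty,s_1),\qquad Z=0\ \mbox{ on }(s_1,s_2),\qquad Z<0\ \mbox{ on }(s_2,y_-).
$$

On each of these intervals $(\rho,u,p)$ is locally Lipschitz, by (\ref{branch}), and (\ref{limcons}) becomes
$$
\xi\rho'+\rho u'=0,\qquad\rho\xi u'+p'=0,\qquad3\xi p'+5pu'=0 .
$$
The determinant of this system is $\xi Z$. Thus $U=U_l$ on the first interval, and $U$ is constant on the third. On the first interval $\xi>c_s$, so $J(s_1)>0$ and $s_1<y_-$. On the second interval $u-c_s=y$, and $p\rho^{-5/3}$ and $u+3c_s$ are constant; this is a centered $1$-rarefaction.

If $s_1<s_2$, then $U$ is continuous on $\Omega$, by (\ref{branch}). If $s_1=s_2$, then either $\Delta(s_1)=0$ and there is no wave, or $U$ jumps at $s_1$ from $\xi>c_s$ to $0<\xi<c_s$, while $J,P,q$ are continuous. Such a jump is a Lax $1$-shock.

Finally, recall that $J(y_-)=0$. If $s_2<y_-$, the last constant state has velocity $y_-$ and pressure $P(y_-)>0$. If $s_2=y_-$, the rarefaction ends with $\rho\,c_s=0$, that is, in a vacuum, and $P(y_-)=0$. In both cases $q(y_-)=0$.

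\medskip
{\sl Step 5: the middle region.} The same description holds on $(y_+,\infty)$, with a $3$-wave. On $[y_-,y_+]$, the function $P$ is a constant $p_*$, and (\ref{limflux}) gives
$$
0=q(y_-)-q(y_+)\ge3\,p_*\,(y_+-y_-).
$$
If $p_*>0$, then $y_-=y_+$. The two middle states have the same velocity and pressure, so they are joined by a contact discontinuity. If $p_*=0$, both waves are rarefactions that end in a vacuum, and by (\ref{cons}),
$$
\int_{y_-}^{y_+}(\rho_k+m_{2,k})\,dy\le(J_k+q_k)(y_-)-(J_k+q_k)(y_+)\to0 .
$$
In both cases $U$ is the classical Riemann solution, and the first assertion of Theorem~\ref{th2} is proved.

Now let $I$ be a compact interval containing no shock speed. We enlarge it to an interval $[y_1,y_2]$ with the same property, whose endpoints lie outside $[y_-,y_+]$ and outside the null sets of Step 3. Since $U$ conserves entropy away from shocks,
$$
S(y_1)-S(y_2)=\int_{y_1}^{y_2}\int\beta(M_U)\,dv\,dy\le\liminf\int_{y_1}^{y_2}\int\beta(F_k)\,dv\,dy,
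$$
where we used (\ref{betalow}) and Fatou's lemma. As $S_k(y_i)\to S(y_i)$, the inequality (\ref{locent}) gives $\eps_k^{-1}\int_{y_1}^{y_2}D(F_k)\,dy\to0$. This completes the proof of Theorem~\ref{th2}. \qed

\section{Generalizations}

The results extend to a gas in the half-space $x>0$, with initial state $U_r$ and specular reflection at the wall:
$$
f(t,0,v_1,v_\perp)=f(t,0,-v_1,v_\perp).
$$
Indeed, take $U_l=(\rho_r,-u_r,\theta_r)$. The construction of Section~\ref{sec-exist} can be carried out among the functions invariant under $(y,v_1)\mapsto(-y,-v_1)$, since the map $\mathcal S$ and the weak limits preserve this symmetry. The restriction to $y>0$ then solves the boundary-value problem. By Theorem~\ref{th2}, it converges to the Maxwellian of the solution of the piston problem, whatever the Mach number. This solution contains a reflected shock if $u_r<0$ and a rarefaction if $u_r>0$, with a vacuum next to the wall if $u_r>3\sqrt{5\theta_r/3}$.

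A transverse velocity common to both states can be removed by a Galilean transformation. A jump in the transverse velocity is not covered, because Lemma~\ref{povzner} uses axisymmetry. We also leave open the uniqueness of $F^\eps$ for fixed $\eps$, and the rate of convergence.

\end{document}
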